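# Small Set Expansion Below the Logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anand, Lee, Li and Saranurak gave an $O(\log k)$-approximation for Small Set Expansion, where $k$ is the number of edges cut by the optimum. Their output may exceed the size bound by a constant factor. We give an $O(\log^{3/4}k)$-approximation that obeys the size bound exactly. To our knowledge, no $o(\log n)$-approximation for all set sizes was known, even with constant violation of the size bound.

We also obtain the ratio $O(\sqrt{\log k})$ for Small Set Expansion with size violation $O(k^\eta)$, for Sparsest Cut, and for Vertex Sparsest Cut. The last result answers a question of Anand et al. The main new step treats the distances of an SDP solution as resistances and rounds the resulting random walk.

## 1 Introduction

For a vertex set $S$ in an $n$-vertex graph, let $\delta(S)$ be the number of edges leaving $S$. In **Small Set Expansion** we are given $\phi$ and $s<n$, and seek a nonempty $S$ with $|S|\le s$ and $\delta(S)\le\phi|S|$. The case $s=n/2$ is **Sparsest Cut**.

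Sparsest Cut has the $O(\sqrt{\log n})$-approximation of Arora, Rao and Vazirani [ARV09]. The known ratios for Small Set Expansion are weaker. Räcke's trees [Räc08] give $O(\log n)$. If the output may be a constant factor too large, Bansal et al. [BFK+14] obtain $O(\sqrt{\log n\log(n/s)})$. Anand, Lee, Li and Saranurak [ALLS24] obtain $O(\log k)$, where $k=\delta(S)$, building on an $O(\log s)$-approximation of Hasan and Chwa.

When $s=\sqrt n$ and $k=n^{\Omega(1)}$, all these ratios are $\Theta(\log n)$. Can one beat the logarithm for every $s$? We show that one can, with a ratio depending only on $k$.

### 1.1 Our results

**Edge cuts.** An *$(\alpha,\beta)$-approximation* returns a nonempty $S'$ with $|S'|\le\beta s$ and $\delta(S')\le\alpha\phi|S'|$, or reports that the instance is infeasible. As in [ALLS24], $k$ is the least value of $\delta(S)$ over feasible sets $S$. All algorithms in this subsection run in randomized polynomial time and succeed with high probability.

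**Theorem 1.1.** *Small Set Expansion has an $(O(\log^{3/4}k),\,1)$-approximation.*

With some slack in the size, the exponent drops to $1/2$.

**Theorem 1.2.** *For every fixed $\eta\in(0,1)$, Small Set Expansion has an $(O(\sqrt{\log k}),\,O(k^\eta))$-approximation.*

**Theorem 1.3.** *Sparsest Cut has an $O(\sqrt{\log k})$-approximation.*

**Vertex cuts.** A *vertex cut* is a partition $(L,C,R)$ of the vertices with no edge between $L$ and $R$. Its sparsity is $|C|/(|C|+\min(|L|,|R|))$. Anand et al. asked whether the sparsest vertex cut has a $\mathrm{polylog}(k)$-approximation.

**Theorem 1.4.** *If there is a vertex cut of sparsity at most $\phi$ with $|C|=k$, one can find a vertex cut of sparsity $O(\phi\sqrt{\log k})$.*

| Problem | [ALLS24] | This paper |
|---|---|---|
| Small Set Expansion | $(O(\log k),O(1))$ | $(O(\log^{3/4}k),1)$ and $(O(\sqrt{\log k}),O(k^\eta))$ |
| Sparsest Cut | $O(\log k)$ | $O(\sqrt{\log k})$ |
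| Vertex Sparsest Cut | $O(\log k+\log\log n\phi)$ | $O(\sqrt{\log k})$ |

Improving the ratio in Theorem 1.3 would improve on [ARV09]. The natural target for Small Set Expansion is therefore $(O(\sqrt{\log k}),1)$. We do not reach it.

### 1.2 Technical highlight

The rounding in [BFK+14] loses $\sqrt{\log n}$ in passing from the SDP metric to Euclidean distances. It loses another $\sqrt{\log(n/s)}$ in cutting Euclidean space into small pieces. We avoid most of the second loss by using a random walk. Here the technique of [ARV09] serves to show that the walk mixes slowly.

A separate argument, based on minimum cuts, removes the size violation at the cost of a constant factor in the ratio.

### 1.3 Related work

Feige, Hajiaghayi and Lee [FHL08] obtained $O(\sqrt{\log k})$ for balanced separators. Kwok and Lau [KL12] and Oveis Gharan and Trevisan [OT12] proved analogues of Theorem 1.2 with a Cheeger-type square-root loss in conductance.

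We borrow the following ideas.

- Sample sets come from Feige and Mahdian [FM06]. Their use in turning $\log s$ into $\log k$ comes from [ALLS24].
- Our SDP is essentially that of [BFK+14]. Lemma 5.4 does the job of the orthogonal separators [CMM06] used there.
- Lemma 5.1 is a local form of the structure theorem of [ARV09], and its proof follows the exposition of Barak and Steurer [BS16]. Chang, Naor and Ren [CNR25] give more general local statements.
- Lemma 5.3 adapts the trace argument of Arora, Barak and Steurer [ABS15].
- Section 7 uses uncrossing as in [BFK+14], and cut improvement in the spirit of Andersen and Lang [AL08].

## 2 Overview

A sample set replaces vertex counts by terminal counts, so that the target set holds $t=O(k^2)$ terminals. We solve an SDP and keep the vectors of a single length scale. It remains to divide the terminals into groups of size about $t$ while cutting few edges.

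The SDP makes each terminal correlate with only about $t$ others. So the $N$ terminal vectors have effective rank $\Omega(N/t)$. We approximate them by vectors that are $O(\sqrt{\log t})$-Lipschitz in the SDP metric, and the rank bound survives this approximation. Consequently, the random walk whose resistances are the SDP lengths has many eigenvalues of order $\log t$.

For a parameter $\mu$, the level sets of this walk give pieces with $O(te^{\mu})$ terminals, at a loss of $O(\log t/\sqrt\mu)$. These pieces are too large only by a factor $O(e^\mu)$. Euclidean partitioning therefore finishes the job at a loss of $O(\sqrt{\mu\log t})$. The two losses add, and $\mu=\sqrt{\log t}$ gives $O(\log^{3/4}t)$.

**Organization.** Section 4 constructs sample sets, and Section 5 contains the rounding. Section 6 proves Theorems 1.2 and 1.3. Sections 7 and 8 prove Theorems 1.1 and 1.4.

## 3 Preliminaries and notation

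**Graphs.** As in [ALLS24], the input $G=(V,E)$ is connected, undirected and unweighted. Parallel edges are allowed. We write $E(U)$ for the edges inside $U$, and $e(A,B)$ for the number of edges between disjoint sets $A$ and $B$. Terminals form a multiset of vertices, and all sums and cardinalities over terminals count multiplicity. We put $\log x=\max(1,\ln x)$.

**Algorithms.** We ignore numerical error in convex programs and eigenvector computations, as is customary. Randomized steps are repeated to amplify their success probability.

We may assume that $k$ and $|S|$ are known. Indeed, try all pairs $(k',p)$ with $p\le s$ and $1\le k'\le\phi p$, in increasing order of $k'$. Stop at the first output that meets the guarantee for its pair, and report infeasibility if there is none.

**Spread vectors.** For vectors $(x_u)$ indexed by vertices, let $d(u,v)=\|x_u-x_v\|^2$. The vectors are *$t$-spread* on terminals $T$ if squared distances obey the triangle inequality on $\{x_u\}\cup\{0\}$, and
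$$\sum_{v\in T}\langle x_u,x_v\rangle\le t\|x_u\|^2\qquad\text{for all }u\in T.$$
The triangle inequalities involving $0$ give
$$0\le\langle x_u,x_v\rangle\le\|x_u\|^2,\qquad \big|\|x_u\|^2-\|x_v\|^2\big|\le d(u,v).\tag{1}$$
Hence being $t$-spread is preserved by scaling and by deleting vertices. We use two consequences.

- **(S1)** If $u\in T$, $\|x_u\|\ge1$ and $\rho<1$, then at most $t/(1-\rho)$ terminals $v$ have $\|x_v-x_u\|\le\rho$. This is because each such $v$ has $\langle x_u,x_v\rangle\ge(1-\rho)\|x_u\|^2$.
- **(S2)** If all $\|x_u\|^2\le2$, then $\|\sum_{u\in T}c_ux_u\|^2\le2t\sum_{u\in T}c_u^2$ for all reals $c_u$. This is because the Gram matrix is symmetric and nonnegative, with row sums at most $2t$.

**Standard tools.** Let $g$ denote a standard Gaussian vector.

- **(T1)** If $\|w_1\|,\dots,\|w_M\|\le\kappa$, then $\max_i\langle g,w_i\rangle$ has mean at most $\kappa\sqrt{2\ln M}$ and variance at most $\kappa^2$.
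- **(T2)** Let $\Pi$ have $J$ rows of independent centered Gaussian entries of variance $1/J$. For $w\ne0$, we have $\mathbb E\|\Pi w\|\le\|w\|$ and $\Pr[\|\Pi w\|\le\|w\|/2]\le e^{-J/4}$.
- **(T3)** [CCG+98] Given finitely many points in $\mathbb R^J$ and $\rho>0$, one can efficiently sample a partition into parts of diameter at most $\rho$ that separates any two points $a,b$ with probability $O(\sqrt J)\|a-b\|/\rho$.

## 4 Sample sets

The following form of the edge sample sets of [ALLS24] is convenient for us.

**Lemma 4.1.** *Let $G$ be connected and $a:V\to\mathbb Q_{\ge0}$. One can compute terminals $T$ such that every $W\subseteq V$ satisfies*
$$a(W)-\delta(W)-1\le|W\cap T|\le a(W)+\delta(W).$$

*Proof.* Root a spanning tree, and let $A_v$ be the total weight of the subtree at $v$. Place $\lfloor A_v\rfloor-\sum_c\lfloor A_c\rfloor\ge0$ terminals at $v$, where $c$ ranges over the children of $v$.

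Then $a(v)$ minus this number is $\{A_v\}-\sum_c\{A_c\}$, where braces denote fractional parts. When we sum over $v\in W$, the terms of tree edges inside $W$ cancel. Each tree edge leaving $W$ contributes at most $1$ in absolute value, and the root contributes a value in $[0,1)$. ∎

## 5 Partitioning spread vectors

Throughout this section, $H$ is a graph on a vertex set $U$, with $N\ge1$ terminals $T$. We are given $t$-spread vectors with $1\le\|x_u\|^2\le2$ for all $u\in U$, and a number
$$\Lambda>\sum_{uv\in E(H)}d(u,v).$$
The *cost* of a family of disjoint sets is the sum of their boundary sizes $\delta_H(W)$. Hidden constants may depend on the fixed parameters $\sigma,\epsilon,\eta$.

### 5.1 Lipschitz approximation

**Lemma 5.1.** *Fix $\sigma\in(0,1)$. There are a number $\Delta=\Omega(1/\sqrt{\log t})$, with $\Delta\le1/4$, and efficiently computable functions $f_g:U\to[-1,1]$ such that:*

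1. *$|f_g(u)-f_g(v)|\le 2d(u,v)/\Delta$ for all $g,u,v$;*
2. *the expected number of terminals $u$ with $f_g(u)\ne\operatorname{sgn}\langle g,x_u\rangle$ is at most $3\sigma N$.*

*Proof.* Put $\kappa=\sigma^2/2$, $K=\lceil\sqrt{2\ln(2t)}\rceil$ and $\Delta=\kappa^2/K$. Call a terminal $u$ *low* if $\langle g,x_u\rangle\le-\sigma$, and *high* if $\langle g,x_u\rangle\ge\sigma$.

Scan the unordered pairs of terminals in a fixed order, and greedily build a maximal matching $M_g$ of low–high pairs with $d\le\Delta$. Replacing $g$ by $-g$ gives the same matching with low and high exchanged. So the events "$u$ is matched and low" and "$u$ is matched and high" have the same probability $p_u$. Let $P=\sum_up_u=\mathbb E|M_g|$. We claim that $P\le\sigma N$.

For $u\in T$ and $0\le j\le K$, define
$$Y_j(u)=\max\{\langle g,x_v-x_u\rangle: v\in T,\ d(u,v)\le j\Delta\},\qquad \Phi_j=\sum_{u\in T}p_u\,\mathbb EY_j(u).$$
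Each $v$ in this maximum has $\|x_v-x_u\|\le\kappa\le1/2$, so by (S1) there are at most $2t$ of them. By (T1), $\mathbb EY_j(u)\le\kappa K$. The variance bound in (T1) also gives, for every event $\mathcal A$,
$$\big|\mathbb E[Y_j(u)\mathbf 1_{\mathcal A}]-\Pr[\mathcal A]\,\mathbb EY_j(u)\big|\le\kappa.$$

If a low $u$ is matched to a high $v$, the triangle inequality gives $Y_{j+1}(u)\ge Y_j(v)+2\sigma$. Summing over $M_g$ and taking expectations yields
$$\Phi_{j+1}\ge\Phi_j+2\sigma P-2\kappa N.$$
Since $\Phi_0=0$ and $\Phi_K\le\kappa KN$, we get $2\sigma P\le3\kappa N$. This proves the claim.

Let $Q_g$ be the set of unmatched low terminals, and define
$$f_g(u)=\min\{1,\,-1+2d(u,Q_g)/\Delta\},$$
where $d(u,\emptyset)=\infty$. Property 1 is immediate. The function is $-1$ on $Q_g$, and by maximality it is $1$ on unmatched high terminals. In expectation, at most $2\sigma N$ terminals are matched and at most $\sigma N$ are neither low nor high. Property 2 follows. ∎

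**Corollary 5.2.** *Fix $\epsilon\in(0,1)$. For some $D=O(\sqrt{\log t})$, one can compute vectors $(y_u)_{u\in U}$ with*
$$\|y_u\|\le2,\qquad\|y_u-y_v\|\le D\,d(u,v),\qquad\sum_{u\in T}\|y_u-x_u\|^2\le\epsilon^4N.$$

*Proof.* The requirements are convex in $y$, so it suffices to show that they are feasible. Apply Lemma 5.1 with $\sigma=\epsilon^4/40$, and set
$$y_u=\sqrt{\pi/2}\;\|x_u\|\;\mathbb E[f_g(u)\,g].$$
Replacing $f_g(u)$ by $\operatorname{sgn}\langle g,x_u\rangle$ in this formula gives exactly $x_u$.

Bessel's inequality says that $\|\mathbb E[h(g)g]\|^2\le\mathbb E\,h(g)^2$ for every real function $h$. Hence $\|y_u\|\le\sqrt\pi$, and $\sum_{u\in T}\|y_u-x_u\|^2\le4\pi\cdot3\sigma N\le\epsilon^4N$. By (1), $|\|x_u\|-\|x_v\||\le d(u,v)/2$. Therefore
$$\|y_u-y_v\|\le\sqrt{\pi/2}\,\big(2\sqrt2/\Delta+1/2\big)\,d(u,v),$$
and we may take $D=4/\Delta$. ∎

### 5.2 Coarse pieces from a random walk

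**Lemma 5.3.** *Fix $\epsilon\in(0,1/12]$, and let $1\le\mu\le\log t$. One can find disjoint sets, each with $O(te^\mu)$ terminals, that cover at least $(1-\epsilon)N$ terminals and have cost $O(\log t/\sqrt\mu)\,\Lambda$.*

*Proof.* Discard isolated nonterminals. Choose positive edge lengths $\ell_{uv}\ge d(u,v)$ with total at most $\Lambda$. Give each vertex the mass
$$m(u)=(\text{number of terminals at }u)+\frac N\Lambda\sum_{e\ni u}\ell_e.$$
Thus $m(U)\le3N$. The masses stay fixed throughout the proof. Take $y$ and $D$ from Corollary 5.2, and put
$$\lambda=\frac{D^2}{\epsilon^4},\qquad B=\frac{384\,te^\mu}{\epsilon^2},\qquad\gamma=\frac{\lambda\ln B}{\mu}=O\!\left(\frac{\log^2t}{\mu}\right).$$

We will show that in any $R\subseteq U$ with at least $\epsilon N$ terminals, one can find a nonempty $W\subseteq R$ with
$$m(W)\le8B,\qquad e(W,R\setminus W)\le\sqrt{8\gamma}\,\frac\Lambda N\,m(W).\tag{2}$$
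This suffices. Starting from $R=U$, remove such sets until fewer than $\epsilon N$ terminals remain. Each set has at most $8B$ terminals, and at most $3\sqrt{8\gamma}\,\Lambda$ edges are cut in total.

*Step 1: the walk.* Fix $R$ and let $T_R=T\cap R$. For functions on $R$, write $\|h\|_m^2=\sum_um(u)h(u)^2$ and
$$\mathcal E(h)=\frac N\Lambda\sum_{uv\in E(R)}\frac{(h(u)-h(v))^2}{\ell_{uv}},\qquad(\mathcal Lh)(u)=\frac{N}{\Lambda\, m(u)}\sum_{v:\,uv\in E(R)}\frac{h(u)-h(v)}{\ell_{uv}}.$$
The operator $\mathcal L$ is self-adjoint for the $m$-weighted inner product, and its quadratic form is $\mathcal E$. Let $(\psi_i)$ be an orthonormal eigenbasis, with eigenvalues $\lambda_i\ge0$. Put
$$w_i=\sum_{u\in T_R}\psi_i(u)^2,\qquad I=\{i:\lambda_i\le\lambda\}.$$

*Step 2: the small eigenvalues have large weight.* Expand $y_u=\sum_i\psi_i(u)a_i$ on $R$, with vector coefficients $a_i$. The norm and Lipschitz bounds on $y$ give
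$$\sum_i\|a_i\|^2\le4m(R)\le12N,\qquad\sum_i\lambda_i\|a_i\|^2\le\frac N\Lambda\sum_eD^2\ell_e\le D^2N.$$
Let $z_u=\sum_{i\in I}\psi_i(u)a_i$. Then
$$\sum_{u\in T_R}\|y_u-z_u\|^2\le\sum_{i\notin I}\|a_i\|^2\le D^2N/\lambda=\epsilon^4N.$$
It follows that $\sum_{u\in T_R}\|x_u-z_u\|^2\le4\epsilon^4N\le\epsilon N/2$.

Now use $2\langle x_u,z_u\rangle\ge1-\|x_u-z_u\|^2$, followed by Cauchy–Schwarz and (S2):
$$\frac{\epsilon N}4\le\sum_{u\in T_R}\langle x_u,z_u\rangle=\sum_{i\in I}\Big\langle a_i,\sum_{u\in T_R}\psi_i(u)x_u\Big\rangle\le\sqrt{12N}\,\Big(2t\sum_{i\in I}w_i\Big)^{1/2}.$$
Therefore
$$\sum_{i\in I}w_i\ge\frac{\epsilon^2N}{384\,t}.\tag{3}$$

*Step 3: the walk from some terminal stays concentrated.* For $u\in T_R$ and $\tau\ge0$, let
$$h_u=e^{-\tau\mathcal L}\big(\mathbf 1_u/m(u)\big)=\sum_ie^{-\tau\lambda_i}\psi_i(u)\psi_i.$$
This is the density at time $\tau$ of the continuous-time walk started at $u$. In particular, $h_u\ge0$ and $\sum_vm(v)h_u(v)=1$. Define
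$$Z(\tau)=\sum_{u\in T_R}\|h_u\|_m^2=\sum_iw_ie^{-2\tau\lambda_i}.$$
Then $Z(0)=\sum_{u\in T_R}1/m(u)\le N$.

Fix $\tau=\mu/(2\lambda)$. By (3), $Z(\tau)\ge N/B$. Since $\ln Z$ is convex,
$$\sum_{u\in T_R}\mathcal E(h_u)=-\frac{Z'(\tau)}2\le\frac{Z(\tau)}{2\tau}\ln\frac{Z(0)}{Z(\tau)}\le\gamma Z(\tau).$$
These two bounds give
$$\sum_{u\in T_R}\big(\mathcal E(h_u)/\gamma+1/B\big)\le2\sum_{u\in T_R}\|h_u\|_m^2.$$
So some $h=h_u$ satisfies both $\mathcal E(h)\le2\gamma\|h\|_m^2$ and $\|h\|_m^2\ge1/(2B)$.

*Step 4: a level set.* Let $c=\|h\|_m^2/4$ and $f=\max(h-c,0)$. By Markov's inequality, the support of $f$ has mass at most $1/c\le8B$. Since $f^2\ge h^2-2ch$, we have $\|f\|_m^2\ge\|h\|_m^2/2$. Thus $\mathcal E(f)\le\mathcal E(h)\le4\gamma\|f\|_m^2$.

For $W_\theta=\{v\in R:f(v)^2>\theta\}$, we have $\int_0^\infty m(W_\theta)\,d\theta=\|f\|_m^2$. On the other hand, Cauchy–Schwarz gives
$$\begin{aligned}\int_0^\infty e(W_\theta,R\setminus W_\theta)\,d\theta&=\sum_{uv\in E(R)}|f(u)^2-f(v)^2|\\&\le\Big(\sum_{uv}\frac{(f(u)-f(v))^2}{\ell_{uv}}\Big)^{1/2}\Big(\sum_{uv}\ell_{uv}(f(u)+f(v))^2\Big)^{1/2}\\&\le\frac\Lambda N\sqrt{2\,\mathcal E(f)\,\|f\|_m^2}\ \le\ \sqrt{8\gamma}\,\frac\Lambda N\,\|f\|_m^2.\end{aligned}$$
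Some nonempty $W_\theta$ therefore satisfies (2). We find it by trying all level sets of all the functions $h_u$. ∎

### 5.3 Refining the pieces

**Lemma 5.4.** *Fix $\epsilon\in(0,1/12]$ and let $t'\ge t$. Suppose we are given disjoint sets with at most $Q$ terminals each. One can partition them, and discard parts holding at most $2\epsilon N$ terminals in total, so that every remaining part has at most $(1+8\epsilon)t'$ terminals. The cost grows by $O\big(\sqrt{\log t\,\log(Q/t')}\big)\Lambda$.*

*Proof.* Take $y$ from Corollary 5.2, and let $J=\lceil4\log(8Q/(\epsilon^2t'))\rceil$. Project the vectors $y_u$ to $\mathbb R^J$ as in (T2). Partition each given set by (T3), with $\rho=\epsilon/2$. The expected number of newly cut edges is $O(D\sqrt J)\Lambda$.

Call $u$ and $v$ *far* if $\|y_u-y_v\|>\epsilon$. A far pair shares a part with probability at most $e^{-J/4}$. Call a terminal *crowded* if its part contains at least $\epsilon t'$ terminals far from it. Each terminal is crowded with probability at most $Qe^{-J/4}/(\epsilon t')\le\epsilon/8$.

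Call a terminal *bad* if $\|x_u-y_u\|>\epsilon$, and *good* otherwise. There are at most $\epsilon^2N$ bad terminals. By (S1), for each good $u$, at most $t/(1-3\epsilon)\le(1+4\epsilon)t'$ good terminals are not far from $u$.

Discard all parts with more than $(1+8\epsilon)t'$ terminals. They are of two kinds.

- Parts in which more than an $\epsilon$ fraction of the terminals are bad hold at most $\epsilon N$ terminals in total.
- Any other discarded part has at least $(1-\epsilon)(1+8\epsilon)t'\ge(1+5\epsilon)t'$ good terminals, so all its good terminals are crowded. Such parts hold at most $\epsilon N/4$ terminals in expectation.

With probability at least $1/2$, both this last count and the number of newly cut edges are at most four times their expectations. ∎

**Theorem 5.5.** *Fix $\epsilon,\eta\in(0,1)$. One can find disjoint sets, with at most $Q$ terminals each, that cover at least $(1-\epsilon)N$ terminals and have cost at most $\alpha\Lambda$, for each of the following choices:*

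- *(a) $\alpha=O(\log^{3/4}t)$ and $Q=(1+\epsilon)t$;*
- *(b) $\alpha=O(\sqrt{\log t})$ and $Q=O(t^{1+\eta})$;*
- *(c) $\alpha=O(\sqrt{\log t})$ and $Q=(1+\epsilon)\max(t,N/2)$.*

*Proof.* Use the two lemmas with $\epsilon/12$ in place of $\epsilon$. For (a), apply Lemma 5.3 with $\mu=\sqrt{\log t}$, and then Lemma 5.4 with $t'=t$. The cost is $O(\log t/\sqrt\mu+\sqrt{\mu\log t})\Lambda$. For (b), apply Lemma 5.3 with $\mu=\max(1,\eta\log t)$. For (c), apply Lemma 5.4 to the single set $U$, with $t'=\max(t,N/2)$. ∎

## 6 Small Set Expansion and Sparsest Cut via SDP rounding

Section 7 will need to measure sparsity on one vertex set and size on another. We state the rounding result in that form.

**Lemma 6.1.** *Let $G$ be connected, let $X\subseteq Y\subseteq V$, and let $k,p\ge1$ be integers. Suppose some $S$ satisfies*
$$\delta(S)\le k,\qquad|S\cap Y|\le p,\qquad|S\cap X|\ge p/2.$$
*Then one can find $W$ with $W\cap X\ne\emptyset$ and $\delta(W)\le\alpha\frac kp|W\cap X|$, with any one of the following guarantees:*

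- *(a) $\alpha=O(\log^{3/4}k)$ and $|W\cap Y|\le1.01\,p$;*
- *(b) $\alpha=O(\sqrt{\log k})$ and $|W\cap Y|\le O(k^\eta)\,p$, for any fixed $\eta\in(0,1)$;*
- *(c) $\alpha=O(\sqrt{\log k})$ and $|W\cap Y|\le1.01\max(p,|Y|/2)$.*

*Proof.* Put $\epsilon=10^{-3}$ and $M=c_0k^2$, where $c_0$ is a large constant. Let $\omega=M/p$ and $t=(1+\epsilon)M$. Apply Lemma 4.1 to the weights $\omega\mathbf 1_X$ and $\omega\mathbf 1_{Y\setminus X}$. Call the first terminal multiset $T_X$, and let $T$ be the disjoint union of the two. Then
$$|S\cap T|\le M+2k\le t,\qquad|S\cap T_X|\ge M/2-k-1\ge t/3.$$

*The SDP.* Find vectors that are $t$-spread on $T$ and satisfy
$$\sum_{uv\in E}d(u,v)\le k,\qquad\sum_{u\in T}\|x_u\|^2\le t,\qquad\sum_{u\in T_X}\|x_u\|^2\ge t/3.$$
This is feasible: assign one fixed unit vector to all vertices of $S$, and $0$ to the rest.

*Choosing a scale.* For $\theta>0$, define
$$U_\theta=\{u:\theta\le\|x_u\|^2\le2\theta\},\qquad c_\theta=\delta(U_\theta)+\frac1\theta\sum_{uv\in E(U_\theta)}d(u,v).$$
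A vertex $u$ lies in $U_\theta$ exactly when $\theta\in[\|x_u\|^2/2,\|x_u\|^2]$. By (1), $\int_0^\infty c_\theta\,d\theta\le(\frac32+\ln2)k<3k$. Thus
$$\int_0^\infty\Big(|U_\theta\cap T|+\frac{t\,c_\theta}{6k}\Big)d\theta<t\le\int_0^\infty6\,|U_\theta\cap T_X|\,d\theta.$$
Choose $\theta$ at which the left integrand is strictly smaller than the right one. This can be done efficiently, since $U_\theta$ changes only $O(n)$ times. With $N=|U_\theta\cap T|$, we get
$$|U_\theta\cap T_X|>N/6,\qquad c_\theta<\Lambda:=30kN/t.$$

*Rounding.* Apply the corresponding case of Theorem 5.5 to $G[U_\theta]$ and the vectors $x_u/\sqrt\theta$, using $\eta/2$ in case (b). Let $\alpha_0$ and $Q$ be its parameters.

The resulting sets cover at least $N/7$ terminals of $T_X$. Their boundaries in $G$ sum to at most $(\alpha_0+1)\Lambda$. So one of them, $W$, meets $T_X$ and satisfies
$$\delta(W)\le210(\alpha_0+1)\frac kt\,|W\cap T_X|.\tag{4}$$

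*Returning to vertex counts.* We have $\alpha_0=O(\log t)$, with a constant independent of $c_0$. So we can choose $c_0$ such that $210(\alpha_0+1)k/t\le\epsilon$ and $2\le\epsilon M$ for all $k\ge1$. Lemma 4.1 now gives
$$\omega|W\cap X|\ge|W\cap T_X|-\delta(W)\ge|W\cap T_X|/2>0.$$
Together with (4), this yields $\delta(W)\le420(\alpha_0+1)\frac kp|W\cap X|$. Since $\log t=O(\log k)$, this is the claimed ratio. Lemma 4.1 also gives
$$\omega|W\cap Y|\le|W\cap T|+2\delta(W)+2\le(1+2\epsilon)Q+\epsilon M.$$
Substituting $Q$ gives the three size bounds. In case (c) we use $N\le|T|\le\omega|Y|$. ∎

*Proof of Theorems 1.2 and 1.3.* Take $X=Y=V$ and $p=|S|$. Case (b) is Theorem 1.2. For Theorem 1.3 we have $p\le n/2$, so case (c) gives $|W|\le0.505n$. The smaller side of this cut therefore has at least $0.9|W|$ vertices. ∎

## 7 Meeting the size bound exactly

In this section, $\alpha=O(\log^{3/4}k)$ is the ratio of Lemma 6.1(a). We take it to be at least $1$ and nondecreasing in $k$.

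We first restrict the problem to a subgraph only slightly larger than $s$. We then shave off the excess vertices.

**Lemma 7.1.** *Suppose $|S|=s$ and $\delta(S)=k\ge1$, and let $\beta=4\alpha k/s$. One can find disjoint connected sets $P$, each of size at most $1.01s$, that cover at least half of $S$ and satisfy*
$$\delta(W)\le\beta|W|+2e(W,P\setminus W)\qquad\text{for all }W\subseteq P.\tag{5}$$

*Proof.* Maintain a family of disjoint sets, initially empty, with potential $\Psi=\sum_P(\delta(P)-\beta|P|)$. In each round, let $X$ be the set of uncovered vertices. Call Lemma 6.1(a) with this $X$, with $Y=V$ and with $p=s$. Stop if it fails to return a set $W$ with the stated properties.

Otherwise, add $W$ to the family and replace each old $P$ by $P\setminus W$. The sum of the boundaries grows by at most $2\delta(W)$. So $\Psi$ changes by at most
$$2\delta(W)-\beta|W\cap X|\le-\beta/2.$$
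End the round by replacing each set of the family with a subset $P'$ minimizing $\delta(P')-\beta|P'|$. This is a minimum cut computation, and it does not increase $\Psi$.

Since $\Psi\ge-\beta n$, at most $2n$ rounds are completed. With high probability, the last call fails only because $|S\cap X|<s/2$.

By the minimizing property, each final $P$ satisfies $\delta(P)\le\delta(P\setminus W)+\beta|W|$ for all $W\subseteq P$. Combining this with the identity
$$\delta(W)+\delta(P\setminus W)=\delta(P)+2e(W,P\setminus W)$$
gives (5). Finally, split each $P$ into connected components, which preserves (5). ∎

For the shaving step, we must cut off *at least* a prescribed number of vertices.

**Lemma 7.2.** *Let $G$ be connected, let $q,k\ge1$, and suppose some $A^*$ has $|A^*|=q$ and $\delta(A^*)\le k$. Given $q$ and $k$, one can find $A$ with $q\le|A|\le6q$ and $\delta(A)\le36\alpha k$.*

*Proof.* Let $\gamma=2\alpha k$. We maintain a set $A$, initially empty, with $\delta(A)\le17\gamma$ and deficit $r=q-|A|\ge1$. Each round has two steps.

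*Growing.* Let $p=|A^*\setminus A|$, so that $r\le p\le q$. Start with $B=\emptyset$. While $|B\setminus A|<p/2$, apply Lemma 6.1(a) with $X=Y=V\setminus(A\cup B)$, and add its output to $B$. The set $A^*$ witnesses the hypothesis of every call. At the end,
$$p/2\le|B\setminus A|\le2p,\qquad\delta(B)\le\alpha\frac kp|B\setminus A|\le\gamma.$$
Since $p$ is unknown, we try all values up to $q$. Among the outputs with $\delta(B)\le\gamma$ and $|B\setminus A|\le2q$, we keep one maximizing $|B\setminus A|$. It has $|B\setminus A|\ge p/2\ge r/2$.

Let $A_1=A\cup B$, so that $\delta(A_1)\le\delta(A)+\gamma\le18\gamma$. If $|A_1|\ge q$, return $A_1$, which has at most $3q$ vertices.

*Smoothing.* Otherwise $p/2\le|B\setminus A|<r$. Since $|A_1|<|A^*|$, it follows that
$$|A_1\triangle A^*|\le2|A^*\setminus A_1|\le2p\le4r.$$
Use a minimum cut to find $A_2$ minimizing $\delta(A_2)+\frac{4\gamma}r|A_2\triangle A_1|$. Comparison with $A^*$ gives $\delta(A_2)\le k+16\gamma\le17\gamma$. Comparison with $A_1$ gives
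$$|A_2\triangle A_1|\le\frac r{4\gamma}\big(\delta(A)+\gamma-\delta(A_2)\big)\le4.5\,r.\tag{6}$$
If $|A_2|\ge q$, return $A_2$, which has at most $6q$ vertices. Otherwise start the next round with $A_2$.

*Termination.* The deficit of $A_1$ is at most $r/2$. By (6), the deficit $r_2$ of $A_2$ satisfies
$$\ln\frac{r_2}r\le\frac{r_2}r-1\le-\frac14+\frac{\delta(A)-\delta(A_2)}{4\gamma}.$$
So the nonnegative quantity $\ln r+\delta(A)/(4\gamma)$ falls by at least $1/4$ per round. It starts at $\ln q$, so there are $O(\log q)$ rounds. ∎

*Proof of Theorem 1.1.* By decreasing $s$ and $\phi$, we may assume $s=|S|$ and $\phi=k/s$. Apply Lemma 7.1. By (5), it suffices to find one of its sets $P$ and a nonempty $W\subseteq P$ with
$$|W|\le s,\qquad e(W,P\setminus W)=O(\alpha\phi)|W|.$$

We have $\sum_Pe(S\cap P,P\setminus S)\le k$ and $\sum_P|S\cap P|\ge s/2$. So for some $P$, the numbers $p=|S\cap P|$ and $k'=e(S\cap P,P\setminus S)$ satisfy $p\ge1$ and $k'\le\min(k,2\phi p)$. We try all choices of $P$, $p$ and $k'$, and keep the sparsest output of size at most $s$.

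If $|P|\le s$, take $W=P$. Otherwise $P\not\subseteq S$, so $k'\ge1$ because $P$ is connected. There are two cases.

- Suppose $p\le0.99s$. Apply Lemma 6.1(a) in $G[P]$, with $X=Y=P$ and parameters $k',p$. It returns $W$ with $|W|\le1.01p\le s$ and $e(W,P\setminus W)\le2\alpha\phi|W|$.
- Suppose $p>0.99s$. Then $q=|P\setminus S|$ satisfies $1\le q\le0.02s$. Apply Lemma 7.2 in $G[P]$, with witness $A^*=P\setminus S$, and let $W=P\setminus A$. Then $0.88s\le|W|\le p\le s$, and $e(W,P\setminus W)\le36\alpha k=O(\alpha\phi)|W|$. ∎

## 8 Vertex Sparsest Cut

Let $(L,C,R)$ be the promised cut, with $k=|C|$ and $s=|L|\le|R|$. We try all values of $k$ and $s$ and keep the sparsest output. Every vertex cut has sparsity at most $1$. So we may assume $s\ge k$, and aim for sparsity $O(\sqrt{\log k})\,k/s$.

For $Z\subseteq V$, let $\operatorname{out}(Z)$ be $n$ minus the size of the largest component of $G-Z$. Assign the components alternately to two sides, in decreasing order of size. Each side receives at least $(\operatorname{out}(Z)-|Z|)/2$ vertices, so the resulting cut has sparsity at most $2|Z|/\operatorname{out}(Z)$. It therefore suffices to bound $|Z|/\operatorname{out}(Z)$.

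### 8.1 Small separators

We use two published facts.

- The vertex sets of the components of $G-Z$, over all $Z$ with $|Z|\le j$, form a family of VC-dimension $O(j)$ [FM06].
- For a family of VC-dimension $j\ge1$ and any distribution, $O(j)$ independent samples suffice to hit all members of measure at least $1/4$, with probability at least $1/2$ [HW87].

**Lemma 8.1.** *In time $2^{O(k)}\mathrm{poly}(n)$, one can find $Z$ with $|Z|<8\frac ks\operatorname{out}(Z)$.*

*Proof.* Let $\lambda=2k/s$. Draw $\lceil c_0\lambda n\rceil$ independent uniform vertices, for a large constant $c_0$. Since $s\le n/2$, they all miss $L$ with probability $2^{-O(k)}$. Condition on this event, so that the samples are uniform in $V\setminus L$.

Any set of at least $3n/4$ vertices has measure at least $1/4$ under this distribution. So with probability at least $1/2$, the sample hits every component of that size in every $G-Z$ with $|Z|\le\lambda n$. Assume that it does.

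Let $\Gamma(A)$ be the set of neighbors of $A$ outside $A$. Among sets $A$ avoiding the sample, minimize the submodular function $|\Gamma(A)|-\lambda|A|$. The set $L$ has negative value, so $Z=\Gamma(A)$ satisfies $|Z|<\lambda|A|\le\lambda n$.

The set $A$ is a union of components of $G-Z$. If a largest component lies outside $A$, then $\operatorname{out}(Z)\ge|A|$. Otherwise that component avoids the sample, and $\operatorname{out}(Z)\ge n/4\ge|A|/4$. Either way $Z$ is as required. Repeat the experiment $2^{O(k)}\log n$ times. ∎

### 8.2 Large separators

**Lemma 8.2.** *Let $T\subseteq V$, and suppose $t=|L\cap T|$ satisfies $1\le t\le0.6|T|$. Given $t$ and $k$, one can find $Z$ and $N\ge1$ such that $|Z|=O(\sqrt{\log t})\,kN/t$ and every component of $G-Z$ misses $\Omega(N)$ terminals.*

*Proof.* Find $t$-spread vectors and numbers $b_v\ge0$ with
$$\sum_{u\in T}\|x_u\|^2=t,\qquad\sum_vb_v\le k,\qquad d(u,v)\le b_u+b_v\quad\text{for }uv\in E.$$
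The indicators of $L$ and $C$ show that this SDP is feasible. Define $U_\theta$ as in Lemma 6.1, and put
$$c_\theta=|\{v:b_v\ge\theta/8\}|+\frac1\theta\sum_{v:\ \theta/2\le\|x_v\|^2\le5\theta/2}b_v.$$
Then $\int c_\theta\,d\theta\le(8+\ln5)k<10k$, while $\int|U_\theta\cap T|\,d\theta=t/2$. Choose $\theta$ with $c_\theta<20kN/t$, where $N=|U_\theta\cap T|$. Divide $x$ by $\sqrt\theta$ and $b$ by $\theta$, and let $T'=U_\theta\cap T$.

*Two separated sets.* We find $A\subseteq T'$ and $B\subseteq T$, each of size $\Omega(N)$, with $d(A,B)\ge\Delta$. Here $\Delta=\Omega(1/\sqrt{\log t})$ and $\Delta\le1/4$.

Suppose first that some $u\in T'$ has at least $N/2$ terminals of $T'$ within Euclidean distance $0.05$. Let $A$ consist of these, and let $B$ consist of the terminals at Euclidean distance more than $0.1$ from $x_u$. By (S1), $|B|\ge|T|-t/0.9\ge N/3$. We can take $\Delta=1/400$.

Otherwise, at least half of the ordered pairs in $T'$ have $d(u,v)>1/400$. For such a pair, with $\|x_u\|\le\|x_v\|$, inequality (1) gives
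$$\cos^2\angle(x_u,x_v)\le\frac{\langle x_u,x_v\rangle}{\|x_v\|^2}\le1-\frac{d(u,v)}4.$$
So the angle is at least $1/40$, and a random hyperplane separates the pair with probability at least $1/(40\pi)$. The smaller side of the hyperplane thus holds at least $N/(160\pi)$ terminals of $T'$ in expectation.

Apply Lemma 5.1 to $U_\theta$ with $\sigma=10^{-4}$. Let $A$ and $B$ be the terminals of $T'$ where $f_g=-1$ and $f_g=1$, respectively. Then $d(A,B)\ge\Delta$ and $\mathbb E\min(|A|,|B|)\ge N/1000$. So both sets have size $\Omega(N)$ with constant probability.

*The separator.* Choose $r\in(0,\Delta)$ uniformly, and let
$$Z=\{v:|d(v,A)-r|\le2b_v\}.$$
If an edge leaves $\{v:d(v,A)\le r\}$, its endpoint with larger $b_v$ lies in $Z$. Hence no component of $G-Z$ meets both $A$ and $B$.

A vertex $v$ lies in $Z$ with probability at most $\min(1,4b_v/\Delta)$. If $v\in Z$ and $b_v<1/8$, then $d(v,A)\le1/2$, so $1/2\le\|x_v\|^2\le5/2$ by (1). Therefore $\mathbb E|Z|\le4c_\theta/\Delta$, and the best $r$ gives the claimed bound. ∎

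*Proof of Theorem 1.4.* If $k\le\ln n$, use Lemma 8.1. Otherwise, put each vertex in $T$ independently with probability $\omega=\min(1,c_0k^3/s)$, for a large constant $c_0$. Apply Lemma 8.2, trying all values of $t$.

If $\omega=1$, then $t=s\le c_0k^3$ and $\operatorname{out}(Z)=\Omega(N)$, so we are done.

Suppose $\omega<1$. By Chernoff bounds, with probability at least $0.9$ we have $\omega s/2\le t\le2\omega s$ and $t\le0.6|T|$. A binomial variable with mean $\nu$ exceeds $2\nu+a$ with probability at most $e^{-a}$. There are at most $n^{j+1}$ pairs consisting of a set $Z$ of size $j$ and a component $Q$ of $G-Z$. So with probability $1-O(n^{-3})$, all such pairs with $j\ge1$ satisfy
$$|T\setminus Q|\le2\omega|V\setminus Q|+5|Z|\ln n.$$

Apply this to the output $Z$, which is nonempty because $G$ is connected, and to a largest component $Q$. The left side is $\Omega(N)$. Since $\ln n<k$, the last term is $O(\sqrt{\log t})\,k^2N/t$. For large $c_0$, this is at most half of the left side. Hence $N=O(\omega\operatorname{out}(Z))$, and
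$$|Z|=O(\sqrt{\log k})\,\frac{kN}{\omega s}=O(\sqrt{\log k})\,\frac ks\operatorname{out}(Z).\qquad∎$$

## 9 Discussion and Open Problems

**The exponent.** Does Small Set Expansion have an $(O(\sqrt{\log k}),1)$-approximation? The two losses in Theorem 5.5 balance at pieces that are too large by a factor $e^{\sqrt{\log k}}$. Lowering the exponent by our method would require better rounding in that range.

**Running time and bisection.** Our algorithms solve SDPs, so the question in [ALLS24] about an almost-linear-time algorithm for Small Set Expansion is not addressed. Section 7 enforces an upper bound on the size but not an equality, so it does not give an $o(\log n)$-approximation for Minimum Bisection.
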